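\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cI{{\mathcal I}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cO{{\mathcal O}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ab{\bar{\alpha}}
\newcommand\diag{{\rm diag}}
\newcommand\ord{{\rm ord}}
\newcommand\GL{{\rm GL}}
\newcommand\Spec{{\rm Spec}}

\title{Counterexamples to the Revised\\ Dynamical Manin--Mumford Conjecture}
\author{Claude}
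\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the dynamical Manin--Mumford conjecture, as reformulated
by Ghioca and Tucker, is false. It fails for a surface in a nonsingular
projective threefold defined over a number field, and also for a curve
in a complex projective space.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

An endomorphism $f$ of a projective variety $X$ is polarized if it
pulls back some ample line bundle to a higher power of that bundle.
The basic examples are the endomorphisms of degree at least $2$ of
projective spaces, and the multiplication maps of abelian varieties.
For the latter, the preperiodic points are the torsion points. By a
theorem of Raynaud (see \cite{Raynaud}), a subvariety in which these
are dense is a torsion translate of an abelian subvariety, and hence
is preperiodic. Zhang conjectured in \cite{Zhang} that, for any
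polarized endomorphism in characteristic $0$, a subvariety with a
dense set of preperiodic points is preperiodic.

\smallskip

That conjecture was disproved by Ghioca, Tucker and Zhang, who
considered the diagonal in the square of an elliptic curve with
complex multiplication (see \cite{GTZ}, and \cite{Pazuki} for further
examples). There the diagonal is stable under another polarized
endomorphism, which commutes with the given one. This led Ghioca and
Tucker to the present form of the dynamical Manin--Mumford conjecture
(see \cite{GT}): a subvariety $V$ with a dense set of preperiodic
points should be \emph{special}. This means that $V$ lies in a
subvariety $Z$ stable under some iterate $f^n$, and is preperiodic
under a polarized endomorphism of $Z$ that commutes with $f^n$.
The conjecture holds for abelian varieties and for $(\bP^1)^N$ (see
\cite{GT, GNY}), for generic endomorphisms of $\bP^N$ (see
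\cite{Fakhruddin14}), and for many polynomial endomorphisms of the
plane (see \cite{DFR}). For projective spaces, it has been extended to
families by DeMarco and Mavraki (see \cite{DM}). We refer to
\cite{Gauthier-Taflin} for a recent account.

\smallskip

In this article, we disprove the conjecture of Ghioca and Tucker.
We construct subvarieties that have a dense set of preperiodic points
and are not special, in three settings: a surface in a nonsingular
threefold, defined over a number field (Theorem \ref{thm:three});
a curve in a nonnormal surface (Theorem \ref{thm:two}); and a curve or
a surface in a projective space (Theorem \ref{thm:proj}). The last
result also contradicts the conjecture of DeMarco and Mavraki, already
when the base of the family is a point.

\smallskip

The first two examples are twisted forms of that of \cite{GTZ}.
We use a field of complex multiplication in which the prime $2$
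splits. An isogeny of $2$-power degree may then fix some points of
order $2$ and kill others, and it may do so in opposite ways on the
two factors. We build varieties on which a commuting polarized
endomorphism is forced to imitate this behaviour, which no
endomorphism preserving the diagonal can do. The passage to projective
spaces needs a further argument. By a result of Fakhruddin (see
\cite{Fakhruddin03}), every polarized endomorphism extends to some
$\bP^N$; but a subvariety may become special in the process, as there
are more candidates for $Z$. We rule this out for a generic extension,
by showing that its multipliers in the normal directions tell the
periodic cycles apart.

\smallskip

The article proceeds as follows. Section \ref{sec:special} recalls the
conjecture and collects some properties of the abelian surface that
underlies our examples. In Section \ref{sec:examples}, we construct
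the threefold and the surface; the former uses Ritt's theorem on
commuting rational functions. Section \ref{sec:proj} is devoted to
projective spaces. We first study the behaviour of multipliers under
finite morphisms, and the multipliers of a generic extension. We then
reduce the problem to the nonexistence of certain correspondences,
which we check by linearization at a fixed point.

\smallskip

Several questions remain. Our subvarieties become special on a finite
cover of $Z$, and we do not know whether the conjecture holds when
such covers are allowed (see Remark \ref{rem:repair}). Also, our
examples do not contradict the conjecture in terms of tangent spaces
proposed in \cite{GTZ}. Finally, our endomorphisms of $\bP^N$ have
transcendental coefficients and $N$ is large; it would be interesting
to find examples over $\bar{\bQ}$, or with small $N$.

\bigskip

\noindent
{\bf Notation and conventions.}
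The ground field is $\bC$. \emph{Varieties} are projective, reduced
and irreducible; \emph{subvarieties} are closed and irreducible.
Density refers to the Zariski topology. We write $f^n$ for the $n$th
iterate of an endomorphism $f$. A point or a subvariety is
\emph{preperiodic} if it has finitely many images under the $f^n$;
a \emph{cycle} is the orbit of a periodic point.

We will freely use two elementary facts. A finite endomorphism of a
variety lifts uniquely to the normalization. Given a finite morphism
that intertwines two endomorphisms, a subvariety of the source is
preperiodic if and only if its image is. Our general references are
\cite{Hartshorne} for algebraic geometry, \cite{Mumford} for abelian
varieties, and \cite{Milnor} for the iteration of rational functions.

\section{Polarized endomorphisms and special subvarieties}
\label{sec:special}

\subsection{Basic definitions}
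\label{subsec:def}

\begin{definition}\label{def:pol}
An endomorphism $f$ of a variety $X$ is \emph{polarized of weight $q$},
where $q \geq 2$ is an integer, if $f^*(L) \cong L^{\otimes q}$ for
some ample line bundle $L$ on $X$.
\end{definition}

Such an endomorphism is finite and surjective, of degree $q^{\dim(X)}$.
It restricts to a map of degree $q$ on every stable curve. In
particular, each iterate of $f$ has finitely many fixed points.

\begin{definition}\label{def:special}
Let $f$ be a polarized endomorphism of $X$. A subvariety
$V \subseteq X$ is \emph{special} if there exist an integer $n \geq 1$,
a subvariety $Z \subseteq X$ and a polarized endomorphism $\psi$ of $Z$
such that:
\begin{enumerate}
\item[(i)] $V \subseteq Z$ and $f^n(Z) = Z$.
\item[(ii)] $\psi \circ f^n = f^n \circ \psi$ on $Z$.
\item[(iii)] $V$ is preperiodic under $\psi$.
\end{enumerate}
\end{definition}

Here $\psi$ and $f$ need not have the same weight, nor be polarized by
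the same line bundle. Every preperiodic subvariety is special (take
$Z = X$ and $\psi = f$). The conjecture of \cite{GT} reads as follows:

\begin{conjecture}\label{conj:dmm}
Let $f$ be a polarized endomorphism of $X$, and $V \subseteq X$ a
subvariety in which the preperiodic points of $f$ are dense. Then $V$
is special.
\end{conjecture}

We will construct polarized endomorphisms by means of the following:

\begin{lemma}\label{lem:descent}
Let $\Phi$ be a polarized endomorphism of weight $q$ of a variety $Y$,
and $\sigma$ an involution of $Y$ that has no fixed point and commutes
with $\Phi$. Then the induced endomorphism $f$ of $X := Y/\sigma$ is
polarized of weight $q$.
\end{lemma}

\begin{proof}
Let $L_Y$ be an ample line bundle with
$\Phi^*(L_Y) \cong L_Y^{\otimes q}$, and let $L$ be its norm under the
\'etale double cover $\rho : Y \to X$. Then
$\rho^*(L) \cong L_Y \otimes \sigma^*(L_Y)$, and hence $L$ is ample.
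As $\Phi$ is $\sigma$-equivariant, it identifies $\rho$ with its
pull-back under $f$. Norms commute with base change; thus $f^*(L)$ is
the norm of $L_Y^{\otimes q}$, that is, $L^{\otimes q}$.
\end{proof}

With this notation, two morphisms from a variety to $Y$ that have the
same composition with $\rho$ are either equal, or differ by $\sigma$.

\subsection{An abelian surface with complex multiplication}
\label{subsec:cm}

The following notation will be in force in the rest of the article.
Let
\[ K := \bQ(\sqrt{-7}), \quad \alpha := \frac{1 + \sqrt{-7}}{2}, \quad
\Lambda := \bZ[\alpha]. \]
Then $\Lambda$ is the ring of integers of $K$, and its units are
$\pm 1$. We have $\alpha + \ab = 1$ and $\alpha \ab = 2$. Thus,
$\alpha$, $\ab$ and $3$ are pairwise coprime nonunits of $\Lambda$;
in particular, they are multiplicatively independent.

The elliptic curve $E := \bC/\Lambda$ has endomorphism ring $\Lambda$,
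and hence is defined over $\bar{\bQ}$. Denote by $s, t \in E$ the
images of $\alpha/2$ and $\ab/2$. These are points of order $2$, with
respective annihilators $\ab \Lambda$ and $\alpha \Lambda$, and we have
\begin{equation}\label{eqn:st}
\alpha s = s, \quad \ab s = 0, \quad \alpha t = 0, \quad \ab t = t.
\end{equation}
Let $A := E \times E$, with diagonal $\Delta$ and with coordinates
$u_1,u_2$ on the universal cover. Consider the isogeny
\[ \varphi : A \longrightarrow A, \quad
(x,y) \longmapsto (\alpha x, \ab y). \]

\begin{lemma}\label{lem:cm}
\begin{enumerate}
\item[{\rm (i)}] $\varphi$ is polarized of weight $2$, and its
preperiodic points are the torsion points.
\item[{\rm (ii)}] For any $j \geq 0$, the elliptic curve
$\varphi^j(\Delta)$ has tangent line $u_2 = (\ab/\alpha)^j u_1$.
In particular, these curves are pairwise distinct.
\item[{\rm (iii)}] Let $M \in \GL_2(\bC)$ send to itself some lattice
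commensurable with $\Lambda^2$. Assume that $M$ commutes with a
positive power of $\diag(\alpha,\ab)$, and that the line $u_1 = u_2$
has finitely many images under the powers of $M$. Then $M^2$ is the
multiplication by an element of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The pull-back of the divisor $2[0]$ under $\alpha$ is
$2[0] + 2[t]$, which is linearly equivalent to $4[0]$. The same holds
for $\ab$, and this yields the first assertion. The second one follows
from the facts that $\varphi$ stabilizes each finite group $A[m]$, and
that $\varphi^i - \varphi^j$ is an isogeny for $i \neq j$.

(ii) is clear, since $\ab/\alpha$ is not a root of unity.

(iii) As $\alpha^n \neq \ab^n$ for all $n \geq 1$, we have
$M = \diag(\beta_1,\beta_2)$. The assumption on the lattice implies
that $\beta_1,\beta_2$ are algebraic integers of $K$. The assumption
on the line implies that $\beta_1/\beta_2$ is a root of unity. Hence
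$\beta_1 = \pm \beta_2$.
\end{proof}

\begin{example}\label{ex:gtz}
By (i) and (ii), the curve $\Delta$ contains infinitely many
preperiodic points of $\varphi$, but is not preperiodic; this is an
instance of the construction of \cite{GTZ}. It is special, since it is
stable under the multiplication by any $\beta \in \Lambda$, and this
endomorphism is polarized of weight $|\beta|^2$ when $|\beta| > 1$.
In the next section, we modify $A$ so that none of these endomorphisms
survives.
\end{example}

\section{Two nonspecial subvarieties}
\label{sec:examples}

\subsection{A ruled threefold}
\label{subsec:three}

In this subsection, we combine $\varphi$ with the rational function
\[ g : \bP^1 \longrightarrow \bP^1, \quad
z \longmapsto \frac{3z}{1 + z^2}, \]
which is odd and has degree $2$. Note that $g(0) = 0$ and $g'(0) = 3$.

\begin{lemma}\label{lem:g}
\begin{enumerate}
\item[{\rm (i)}] No critical point of $g$ is periodic.
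\item[{\rm (ii)}] Let $h$ be a rational function of degree at least $2$
that commutes with some iterate of $g$. Then $\deg(h)$ is a power of
$2$, and $h$ is not an even function.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The critical points are $\pm 1$. Their orbits are contained in
$\bP^1(\bQ)$, whereas their preimages are the roots of
$z^2 \mp 3z + 1$, which are irrational.

(ii) We use Ritt's theorem (see \cite{Ritt}, and \cite{Eremenko} for
another proof): two commuting rational functions of degrees at least
$2$ have a common iterate, unless each of them is a Latt\`es map or is
conjugate to a power map or, up to sign, to a Chebyshev polynomial.
These exceptional maps are postcritically finite, and hence all their
cycles are repelling or superattracting (see \cite[\S 14]{Milnor}).
But $g$ fixes $\sqrt{2}$ with multiplier $-1/3$. Thus, no iterate of
$g$ is exceptional, and $h^i = g^j$ for some $i,j \geq 1$. This gives
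the assertion on the degree. If $h$ were even, then the nonconstant
odd function $g^j$ would be even as well, which is absurd.
\end{proof}

Let $\tau := (s,t) \in A$; by (\ref{eqn:st}), this point of order $2$
is fixed by $\varphi$. Consider the variety $Y := A \times \bP^1$,
equipped with the maps
\[ \Phi(w,z) := (\varphi(w), g(z)), \quad
\sigma(w,z) := (w + \tau, -z). \]
Then $\Phi$ is polarized of weight $2$, and $\sigma$ is an involution
that has no fixed point and commutes with $\Phi$. Denote by
\[ \rho : Y \longrightarrow X_1 := Y/\sigma \]
the quotient. By Lemma \ref{lem:descent}, $\Phi$ induces a polarized
endomorphism $f_1$ of weight $2$ of the nonsingular threefold $X_1$.
Finally, let $V_1 := \rho(\Delta \times \bP^1)$. All these objects are
defined over $\bar{\bQ}$, and hence over a number field.

\begin{theorem}\label{thm:three}
The preperiodic points of $f_1$ are dense in the surface $V_1$, but
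$V_1$ is not special.
\end{theorem}

\begin{proof}
The first assertion holds since $\Delta$ has infinitely many torsion
points, and $g$ has infinitely many preperiodic points. For the second
one, we argue by contradiction. Let $n$, $Z$ and $\psi$ be as in
Definition \ref{def:special}. By Lemma \ref{lem:cm} (ii), there are
infinitely many surfaces among the $f_1^{nj}(V_1)$, $j \geq 0$. They
all lie in $Z$, and hence $Z = X_1$. Note that we may replace $\psi$
with any iterate.

\medskip

\noindent
{\bf Step 1:} we show that, after such a replacement, $\psi$ lifts to
an endomorphism of $Y$ of the form
\[ \Psi(w,z) = (\beta w + a, h(z)), \]
where $\beta \in \Lambda$, $a \in A$ and $h$ is a rational function.

Let $B := A/\{ 0, \tau \}$. The first projection of $Y$ induces a
$\bP^1$-bundle $p : X_1 \to B$, having the section $z = 0$. Every
morphism $\bP^1 \to B$ is constant; thus,
$p \circ \psi = \psi_B \circ p$ for a surjective morphism
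$\psi_B : B \to B$. This morphism is an isogeny followed by a
translation. It commutes with the isogeny induced by $\varphi^n$, and
the elliptic curve $p(V_1)$ is preperiodic under it. So Lemma
\ref{lem:cm} (iii) applies to the linear part of $\psi_B$. Replacing
$\psi$ with $\psi^2$, we may assume that this linear part is a scalar
$\beta \in \Lambda$. Then $\psi_B$ lifts to an endomorphism
$w \mapsto \beta w + a$ of $A$. Since $Y = X_1 \times_B A$, it follows
that $\psi$ lifts to a finite endomorphism
\[ \Psi(w,z) = (\beta w + a, h_w(z)) \]
of $Y$. The rational functions $h_w$ all have the same positive
degree. The functions of that degree form an affine scheme, namely,
the complement of the resultant hypersurface in a projective space.
As $A$ is complete and connected, $h_w$ is independent of $w$.

\medskip

\noindent
{\bf Step 2:} we show that $|\beta|^2$ is an even integer, and that
$h$ is not an even function.

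Let $e$ be the weight of $\psi$; then $\Psi$ is polarized of weight
$e$ as well. The curves $\{ w \} \times \bP^1$ are numerically
equivalent, and $\Psi$ maps each of them onto another one with degree
$\deg(h)$. Hence $\deg(h) = e$. By considering the curves
$E \times \{ y \} \times \{ z \}$, we obtain likewise
$|\beta|^2 = e$.

Next, $\Psi \circ \Phi^n$ and $\Phi^n \circ \Psi$ lift the same
endomorphism of $X_1$, and hence $h \circ g^n = \pm g^n \circ h$.
As $g$ is odd, it follows that $h$ commutes with $g^{2n}$. We now
conclude by Lemma \ref{lem:g} (ii).

\medskip

\noindent
{\bf Step 3:} we show that $|\beta|^2$ is odd.

Since $\rho \circ \Psi \circ \sigma = \rho \circ \Psi$, the map
$\Psi \circ \sigma$ equals $\Psi$ or $\sigma \circ \Psi$. The former
case is excluded, as $h$ is not even. Thus, $\beta \tau = \tau$, that
is, $\beta s = s$ and $\beta t = t$. So $\beta - 1$ is divisible by
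$\ab$ and by $\alpha$, and hence by $2$. It follows that $|\beta|^2$
is odd. This contradicts Step 2.
\end{proof}

\subsection{A pinched bielliptic surface}
\label{subsec:two}

In this subsection, we obtain a nonspecial curve. Consider the
involution
\[ \sigma' : A \longrightarrow A, \quad (x,y) \longmapsto (x + s,-y). \]
It has no fixed point, and commutes with $\varphi$ by (\ref{eqn:st}).
Let $\rho' : A \to S := A/\sigma'$ be the quotient; then $S$ is a
bielliptic surface. By Lemma \ref{lem:descent}, $\varphi$ induces an
\'etale endomorphism $f_S$ of $S$, polarized of weight $2$ by some
line bundle $L_S$. The translation by $(0,s)$ commutes with $\sigma'$,
and induces an involution $\theta$ of $S$ without fixed point. We have
$f_S \circ \theta = f_S$, since $\ab s = 0$.

The preperiodic points of $f_S$ form a countable set. So we may choose
a nonsingular hyperplane section $C \subset S$ that contains none of
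them. Then $D := f_S^{-1}(C)$ is a nonsingular ample divisor, and hence
is irreducible. Its genus is at least $2$ by the adjunction formula,
since the canonical class of $S$ is numerically trivial.

We now pinch $S$ along the finite morphism $D \to C$ (see
\cite{Ferrand} for this construction in general). Specifically,
consider the sheaf of algebras
\[ \cA := \cO_S + \cJ \subset (f_S)_*(\cO_S), \quad {\rm where} \quad
\cJ := \cI_C \cdot (f_S)_*(\cO_S), \]
and let $X_2 := \Spec_S(\cA)$. Then $X_2$ is a variety, and $f_S$
factors into finite surjective morphisms
\[ S \stackrel{\nu}{\longrightarrow} X_2
\stackrel{\mu}{\longrightarrow} S. \]
Clearly, $\nu$ restricts to an isomorphism
$S \setminus D \cong X_2 \setminus \mu^{-1}(C)$; in particular, $\nu$
is the normalization. Moreover, $\cA/\cJ \cong \cO_C$ and
$\cJ^2 \subseteq \cI_C \cA \subseteq \cJ$, so that $\mu$ is bijective
above $C$. Thus, \emph{two distinct points of $S$ have the same image
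under $\nu$ if and only if they lie in $D$ and have the same image
under $f_S$}.

Let $f_2 := \nu \circ \mu$. This endomorphism of $X_2$ satisfies
$f_2 \circ \nu = \nu \circ f_S$ and $\mu \circ f_2 = f_S \circ \mu$.
By the latter equality, $f_2$ is polarized of weight $2$ by
$\mu^*(L_S)$. Finally, let $V_2 := \nu(\rho'(\Delta))$.

\begin{theorem}\label{thm:two}
\begin{enumerate}
\item[{\rm (i)}] Let $\psi$ be a finite endomorphism of $X_2$ that
commutes with an iterate of $f_2$. If $V_2$ is preperiodic under
$\psi$, then $\psi$ has degree $1$.
\item[{\rm (ii)}] The curve $V_2$ contains infinitely many preperiodic
points of $f_2$, but is not special.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\psi_S$ be the lift of $\psi$ to $S$; it commutes with some
$f_S^n$. The ramification divisor of $\psi_S$ is effective and
numerically trivial, so that $\psi_S$ is \'etale. View $\pi_1(S)$ as a
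group of affine transformations of $\bC^2$; its translations form the
lattice $\pi_1(A) = \Lambda^2$. The covering
$\psi_S \circ \rho' : A \to S$ corresponds to an abelian subgroup of
finite index of $\pi_1(S)$. Each element of that subgroup commutes
with a sublattice of finite index of $\Lambda^2$, and hence is a
translation. It follows that $\psi_S$ lifts to a finite endomorphism
$\Psi(w) = M w + a$ of $A$.

The maps $\Psi \circ \varphi^n$ and $\varphi^n \circ \Psi$ are equal
or differ by $\sigma'$, which has linear part $\diag(1,-1)$. Hence $M$
commutes with $\diag(\alpha,\ab)^{2n}$. Also, $\Delta$ is preperiodic
under $\Psi$. By Lemma \ref{lem:cm} (iii), we may replace $\psi$ with
$\psi^2$ and assume that $M$ is a scalar $\beta \in \Lambda$.

Next, $\Psi \circ \sigma'$ equals $\Psi$ or $\sigma' \circ \Psi$, and
the former case is excluded by comparing linear parts. Looking at the
first coordinate, we get $\beta s = s$. Therefore, $\Psi$ commutes
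with the translation by $(0,s)$, and $\psi_S$ commutes with $\theta$.

Let $w \in D$. Then $\nu(w) = \nu(\theta(w))$. Applying $\psi$, we see
that the distinct points $\psi_S(w)$ and $\theta(\psi_S(w))$ have the
same image under $\nu$; hence $\psi_S(w) \in D$. So $\psi_S$ restricts
to a finite endomorphism of $D$. Its degree is $|\beta|^2$, since
$\Psi^*$ multiplies all numerical classes of divisors by $|\beta|^2$,
and hence so does $\psi_S^*$. As $D$ has genus at least $2$, we must
have $|\beta| = 1$. Thus, $\deg(\psi) = |\beta|^4 = 1$.

(ii) The images of the torsion points of $\Delta$ are preperiodic.
By Lemma \ref{lem:cm} (ii), the only subvariety of $X_2$ that contains
$V_2$ and is stable under an iterate of $f_2$ is $X_2$ itself. So the
assertion follows from (i).
\end{proof}

\begin{remark}\label{rem:repair}
(i) One may try to amend Definition \ref{def:special} by letting
$\psi$ act on the normalization of $Z$. This accounts for $V_2$, since
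the multiplication by $3$ descends from $A$ to $S$. But it has no
effect on $V_1$, as $X_1$ is nonsingular.

(ii) One may instead ask only that $\psi$ be finite of degree at least
$2$. This accounts for $V_1$, since $(w,z) \mapsto (3w, g(z))$
descends to $X_1$. But it does not account for $V_2$, in view of
Theorem \ref{thm:two} (i).

(iii) Both subvarieties are images of special subvarieties under
finite equivariant morphisms. For $V_2$, this is Example \ref{ex:gtz}.
For $V_1$, note that $\Delta \times \bP^1$ is stable under the
polarized endomorphism $(w,z) \mapsto (\alpha w, g(z))$ of $Y$, which
commutes with $\Phi$. So a natural amendment of Conjecture
\ref{conj:dmm} is to let $\psi$ act on a finite cover of $Z$ to which
$f^n$ lifts.
\end{remark}

For later use, we record some features shared by the two examples:

\begin{lemma}\label{lem:common}
Let $(X,f,V)$ be either $(X_1,f_1,V_1)$ or $(X_2,f_2,V_2)$, and let
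$d := \dim(X)$.
\begin{enumerate}
\item[{\rm (i)}] At every periodic point, $X$ is nonsingular and $f$
is \'etale.
\item[{\rm (ii)}] There exist a fixed point $o \in V$ and analytic
coordinates $u_1,\ldots,u_d$ centered at $o$, in which $f$ is the
linear map $\diag(\alpha,\ab,3)$, resp. $\diag(\alpha,\ab)$. For any
$j \geq 0$, we have $u_2 = \pm (\ab/\alpha)^j u_1$ at all points of
$f^j(V)$ close to $o$.
\item[{\rm (iii)}] There exist finite morphisms
$\iota_1,\iota_2 : E \to X$ such that
$f \circ \iota_1 = \iota_1 \circ \alpha$ and
$f \circ \iota_2 = \iota_2 \circ \ab$. For small $\xi \in \bC$, the
point $\iota_i(\xi)$ satisfies $u_i = \xi$, and its other coordinates
vanish. If $x,x' \in E$ are torsion points such that
$\iota_i(x) = \iota_i(x')$, then $2x = 2x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $X_1$, the periodic points are images of periodic points of
$\Phi$, and we apply Lemma \ref{lem:g} (i). For $X_2$, no periodic
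point lies in $\mu^{-1}(C)$, by the choice of $C$. So $\nu$ identifies
$f_2$ with $f_S$ near every cycle.

(ii) Let $o$ be the image of $(0,0,0) \in Y$, resp. of $(0,0) \in A$.
Take for $u_1,u_2$ the coordinates of Subsection \ref{subsec:cm}, and
for $u_3$ a coordinate that linearizes $g$ at $0$ (Koenigs' theorem,
see \cite[\S 8]{Milnor}). The last assertion follows from Lemma
\ref{lem:cm} (ii), since the involutions act on $A$ with linear parts
$\diag(1,\pm 1)$.

(iii) Let $\iota_1(x)$ be the image of $(x,0,0)$, resp. of $(x,0)$,
and define $\iota_2$ likewise with the second factor. For the last
assertion, note that $D$ contains no preperiodic point. So the two
points of $Y$, resp. $A$, that correspond to $x$ and $x'$ are equal or
exchanged by the involution. As the involution adds $s$ to the first
coordinate, the latter case occurs only if $i = 1$ and $x' = x + s$.
\end{proof}

\section{Endomorphisms of projective spaces}
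\label{sec:proj}

\subsection{Multipliers and finite morphisms}
\label{subsec:mult}

Let $G$ be an endomorphism of a variety $W$, and $w$ a point fixed by
$G^{\ell}$. The \emph{multipliers} at $w$ are the eigenvalues of
$G^{\ell}$ on the cotangent space $\fm_w/\fm_w^2$, counted with
multiplicities. We say that a subgroup $U \subseteq \bC^*$ is
\emph{saturated} if $\bC^*/U$ is torsion-free.

\begin{definition}\label{def:neutral}
Given a saturated subgroup $U$, a periodic point is \emph{$U$-neutral}
if all its multipliers lie in $U$.
\end{definition}

By saturation, the number of multipliers that lie in $U$ does not
depend on the choice of $\ell$.

\begin{lemma}\label{lem:neutral}
Let $\pi : W \to W'$ be a finite morphism that intertwines
endomorphisms $G$ and $G'$, where $W$ is normal. Let $w \in W$ be a
periodic point, $w' := \pi(w)$, and $U$ a saturated subgroup.
\begin{enumerate}
\item[{\rm (i)}] If $w'$ is $U$-neutral, then so is $w$.
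\item[{\rm (ii)}] If $w$ is $U$-neutral, then at least $\dim(W)$
multipliers at $w'$ lie in $U$.
\item[{\rm (iii)}] If $w$ is $U$-neutral, $\pi$ is surjective and $W'$
is normal, then $w'$ is $U$-neutral.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $w$ is fixed. Denote by $(O,\fm)$ and $(O',\fm')$
the completed local rings at $w$ and $w'$. Then $O$ is finite over
$O'$. Also, $O$ is a domain, since normal varieties are analytically
irreducible (see \cite[Chap.~VIII, \S 13]{ZS}).

Each finite-dimensional algebra $O/\fm^j$ is the direct sum of the
generalized eigenspaces of $G^*$. Passing to the inverse limit, we
obtain a decomposition
\[ O = \prod_{\lambda \in \bC} O_{\lambda}, \quad {\rm where} \quad
O_{\lambda} O_{\lambda'} \subseteq O_{\lambda \lambda'}. \]
For $T \subseteq \bC$, let $O_T := \prod_{\lambda \in T} O_{\lambda}$.
The eigenvalues on $O/\fm^j$ are products of multipliers; hence $w$ is
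$U$-neutral if and only if $O = O_U$. The same holds for $O'$, and the
homomorphism $O' \to O$ respects these decompositions.

(i) The image of $O'$ is contained in $O_U$. Suppose that there exists
a nonzero $\xi \in O_{\lambda}$, where $\lambda \notin U$. As $O$ is a
domain, integral over $O'$, we have a relation
\[ \xi^r + a_1 \xi^{r-1} + \cdots + a_r = 0, \]
where $a_1,\ldots,a_r \in O_U$ and $a_r \neq 0$. For $i \geq 1$, the
term in $\xi^i$ lies in $O_{\lambda^i U}$, and $\lambda^i U$ is
disjoint from $U$ (this also holds if $\lambda = 0$). Projecting the
relation to $O_U$ yields $a_r = 0$, a contradiction.

(ii) Choose a basis of $\fm'/\fm'^2$ consisting of generalized
eigenvectors, and lift each of them to the corresponding
$O'_{\lambda}$. The lifts with $\lambda \notin U$ are sent to $0$ in
$O$. So $O$ is finite over a power series ring in the remaining lifts,
and their number is at least $\dim(O) = \dim(W)$.

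(iii) Here $O'$ is a domain of the same dimension as $O$. Thus, the
finite homomorphism $O' \to O$ is injective, and $O' = O'_U$.
\end{proof}

\subsection{Generic extensions}
\label{subsec:ext}

Let $F$ be an endomorphism of $\bP^N$ that stabilizes a subvariety
$X$, and $\Gamma$ a cycle of nonsingular points of $X$. The multipliers
of $F$ at a point of $\Gamma$ consist of $\dim(X)$ \emph{tangent
multipliers}, which are those of $F \vert_X$, and of $N - \dim(X)$
\emph{normal multipliers}.

In the next result, the construction of $F$ is a variant of that of
Fakhruddin (see \cite{Fakhruddin03}); the additional information
concerns the multipliers.

\begin{proposition}\label{prop:ext}
Let $f$ be a polarized endomorphism of a variety $X$. Assume that at
every periodic point, $X$ is nonsingular and $f$ is \'etale. Then
there exist a closed immersion $X \subset \bP^N$ and an endomorphism
$F$ of $\bP^N$ of degree at least $2$, which extends an iterate of $f$
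and has the following property. For every cycle $\Gamma$ of $F$ in
$X$, there exists a saturated subgroup $U_{\Gamma}$ such that:
\begin{enumerate}
\item[{\rm (i)}] No normal multiplier of $\Gamma$ lies in $U_{\Gamma}$.
\item[{\rm (ii)}] Every periodic point in $X \setminus \Gamma$ is
$U_{\Gamma}$-neutral for $F$, as a point of $\bP^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1:} we construct $F$.

Let $f^*(L) \cong L^{\otimes q}$, where we may assume $L$ very ample.
Embed $X$ as a proper subvariety of some $\bP^N$ by sections of $L$,
and denote by $I$ its homogeneous ideal. These data are defined over a
countable algebraically closed subfield $k$ of $\bC$. Each iterate of
$f$ has finitely many fixed points; so all periodic points are
$k$-rational.

Choose $m \geq 1$ so large that, for $e := q^m$, the ideal $I$ is
generated in degrees less than $e$, and every section of
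$L^{\otimes e}$ is the restriction of a form of degree $e$. Then $f^m$
is given by forms $P_0,\ldots,P_N$ of degree $e$ over $k$, having no
common zero in $X$. Let $Q_1,\ldots,Q_r$ be a basis of $I_e$ defined
over $k$. Choose complex numbers $c_{ij}$, algebraically independent
over $k$, and put
\[ F_i := P_i + \sum_{j=1}^r c_{ij} Q_j \quad (0 \leq i \leq N). \]
For $x \in \bP^N \setminus X$, some $Q_j(x)$ is nonzero. Hence the
vanishing of $F_0,\ldots,F_N$ at $x$ imposes $N+1$ independent affine
conditions on the coefficients $c_{ij}$. By counting dimensions, the
coefficients for which there is a common zero lie in a proper closed
subset defined over $k$. So our $F_i$ have no common zero, and define
an endomorphism $F$ that extends $f^m$.

\medskip

\noindent
{\bf Step 2:} we attach a prime element of the polynomial ring
$R := k[c_{ij}] \subset \bC$ to every periodic point of $X$.

For each periodic point $x \in X$, choose a basis over $k$ of the
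normal space $N_x := T_x(\bP^N)/T_x(X)$. The differential of $F$
induces a linear map $N_x \to N_{F(x)}$; let $M_x$ be its matrix. This
is a square matrix whose entries are affine functions of the $c_{ij}$
over $k$. Up to a nonzero scalar that depends on the choice of
homogeneous coordinates, its linear part in the $c_{ij}$ is the map
that sends $v \in N_x$ to the class of the vector
\[ \Big( \sum_{j=1}^r c_{ij} \, (dQ_j)_x(v) \Big)_{0 \leq i \leq N}. \]

Let $y \in X$ be another periodic point. The differentials at $x$ of
the forms in $I_{e-1}$ span $N_x^*$. Multiplying these forms by a
linear form that vanishes at $y$ but not at $x$, we obtain elements of
$I_e$ whose differentials span $N_x^*$ and vanish at $y$. By symmetry,
the map $I_e \to N_x^* \oplus N_y^*$ is surjective. Hence so is the
affine map
\[ (c_{ij}) \longmapsto (M_x, M_y). \]
In other words, the entries of $M_x$ and $M_y$ are part of a system of
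affine coordinates for $R$. It follows that the determinants
$\delta_x := \det(M_x)$ are pairwise nonassociate prime elements of
$R$.

\medskip

\noindent
{\bf Step 3:} we construct $U_{\Gamma}$.

Let $\lambda$ be a normal multiplier of a cycle $\Gamma \subset X$.
It is a root of the characteristic polynomial $\chi \in R[T]$ of the
product of the matrices $M_x$ along $\Gamma$. As $R$ is factorial, the
minimal polynomial $\chi_{\lambda}$ of $\lambda$ over the fraction
field of $R$ is a monic factor of $\chi$ in $R[T]$. Therefore,
\[ \chi_{\lambda}(0) \quad {\rm divides} \quad
\prod_{x \in \Gamma} \delta_x. \]
Moreover, $\chi_{\lambda}(0)$ is not a unit. Indeed, by Step 2, we may
specialize the $c_{ij}$ in $k$ so that one of these matrices vanishes.
Then $\chi$ specializes to a power of $T$, and hence so does
$\chi_{\lambda}$.

For a nonzero element $\xi$ of an extension of finite degree $b$ of
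the fraction field of $R$, with norm ${\rm N}(\xi)$, put
\[ v_{\Gamma}(\xi) := \frac{1}{b} \sum_{x \in \Gamma}
\ord_{\delta_x}({\rm N}(\xi)). \]
This does not depend on the extension, and defines a homomorphism from
a subgroup of $\bC^*$ to $\bQ$. Since $\bQ$ is divisible, $v_{\Gamma}$
extends to a homomorphism $\bC^* \to \bQ$. Its kernel $U_{\Gamma}$ is
saturated.

By the above, $v_{\Gamma}$ is positive on the normal multipliers of
$\Gamma$, and vanishes on those of every other cycle in $X$. It also
vanishes on all tangent multipliers, since these lie in $k^*$. This
proves (i) and (ii).
\end{proof}

\begin{corollary}\label{cor:cycle}
Keep the notation of Proposition \ref{prop:ext}. Let
$Z \subseteq \bP^N$ be a subvariety that strictly contains $X$ and is
stable under $F^n$, and let $\psi$ be a finite endomorphism of $Z$
that commutes with $F^n$. Denote by $\eta : \tilde Z \to Z$ the
normalization, and by $G$, $\tilde \psi$ the lifts of $F^n$, $\psi$.

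Let $z,z' \in \eta^{-1}(X)$ be periodic points of $G$ such that
$\tilde\psi^i(z) = \tilde\psi^j(z')$ for some $i,j \geq 0$. Then
$\eta(z)$ and $\eta(z')$ lie in the same cycle of $F$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the cycle of $\eta(z)$, and suppose that
$\eta(z') \notin \Gamma$. Then $\eta(z')$ is $U_{\Gamma}$-neutral in
$\bP^N$. By Lemma \ref{lem:neutral} (i) applied to the finite morphism
$\tilde Z \to \bP^N$, the point $z'$ is $U_{\Gamma}$-neutral. Now
$\tilde\psi$ commutes with $G$. So $\tilde\psi^j(z')$ is
$U_{\Gamma}$-neutral by (iii) of that lemma, and hence so is $z$ by (i)
applied to $\tilde\psi^i$. By (ii), at least $\dim(Z)$ multipliers of
$F$ at $\eta(z)$ lie in $U_{\Gamma}$. As $\dim(Z) > \dim(X)$, one of
them is a normal multiplier. This contradicts Proposition
\ref{prop:ext} (i).
\end{proof}

\subsection{Correspondences that preserve cycles}
\label{subsec:corr}

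We now return to our two examples, and show that they admit no
expanding correspondence that preserves $V$ and every cycle. The proof
uses the fact that stable subvarieties are locally stable under a
torus, near a fixed point with multiplicatively independent
multipliers; this idea comes from \cite{ABR}.

\begin{proposition}\label{prop:corr}
Let $(X,f,V)$ be either $(X_1,f_1,V_1)$ or $(X_2,f_2,V_2)$. There
exists no closed subset $\Sigma \subseteq X \times X$, with
projections $p_1,p_2 : \Sigma \to X$, that satisfies all of the
following conditions:
\begin{enumerate}
\item[{\rm (a)}] $\Sigma$ is stable under $f^n \times f^n$ for some
$n \geq 1$, and $p_1$ is finite.
\item[{\rm (b)}] $p_1(\Sigma \cap (V \times V)) = V$.
\item[{\rm (c)}] If $(x,x') \in \Sigma$ and $x$ is periodic, then the
orbits of $x$ and $x'$ under $f$ meet.
\item[{\rm (d)}] We have
$p_1^*(L)^{\otimes e_1} \cong p_2^*(L)^{\otimes e_2}$ for some ample
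line bundle $L$ on $X$ and some integers $e_1 > e_2 > 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\Sigma$ exists. We use the notation of Lemma
\ref{lem:common}, and also view $\iota_1,\iota_2$ as maps defined on
$\bC$.

\medskip

\noindent
{\bf Step 1:} we show that there exist $\beta_1, \beta_2 \in \bC$ such
that $\beta_2 = \pm \beta_1$ and
\begin{equation}\label{eqn:lines}
(\iota_i(\xi), \iota_i(\beta_i \xi)) \in \Sigma \quad
{\rm for~all} \quad \xi \in \bC, \quad i = 1,2.
\end{equation}

By (b), there is a subvariety $W$ of $\Sigma \cap (V \times V)$ such
that $p_1(W) = V$; it has dimension $d-1$. Choose a point
$(o,x') \in W$. By (c), we have $f^j(x') = o$ for some multiple $j$ of
$n$. Then $W' := (f^j \times f^j)(W)$ is a subvariety of $\Sigma$ of
dimension $d-1$, which contains $(o,o)$ and is contained in
$f^j(V) \times f^j(V)$.

Denote by $(u,u')$ the coordinates on $X \times X$ near $(o,o)$, and
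let $\kappa := (\ab/\alpha)^j$. On $W'$, we have
$u_2 = \pm \kappa u_1$ and $u'_2 = \pm \kappa u'_1$ near the origin.
If $u_1$ vanished on the germ of $W'$, then so would $u_2$, and the
finite morphism $p_1$ would send this germ to a subspace of dimension
$d-2$. This is impossible. So $W'$ has points $(u,u')$ arbitrarily
close to the origin with $u_1 \neq 0$. At such a point, $u_2 \neq 0$,
and the ratios $\beta_i := u'_i/u_i$ satisfy $\beta_2 = \pm \beta_1$.

Let $J \subset \bC\{ u,u' \}$ be the ideal of the germ of $\Sigma$; it
is stable under pull-back by $f^n \times f^n$. Grade the polynomials
by their degrees in each of the $d$ pairs $(u_i,u'_i)$. The graded
pieces are eigenspaces of this pull-back, with pairwise distinct
eigenvalues, since $\alpha$, $\ab$ and $3$ are multiplicatively
independent. Hence the image of $J$ modulo any power of the maximal
ideal is graded. By Krull's intersection theorem, $J$ is generated by
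multihomogeneous polynomials. So $\Sigma$ coincides near the origin
with a closed algebraic subset $\Sigma_0 \subseteq \bC^{2d}$, stable
under the torus $(\bC^*)^d$ that scales each pair $(u_i,u'_i)$.

Choose a point $(u,u')$ as above, so close to the origin that it lies
in $\Sigma_0$. For $i = 1,2$, the closure of its orbit under the torus
contains the line on which $u'_i = \beta_i u_i$ and all other
coordinates vanish. This proves (\ref{eqn:lines}) for small $\xi$, and
hence for all $\xi$ by analytic continuation.

\medskip

\noindent
{\bf Step 2:} we show that $\beta_1$ is an integer power of $\alpha$,
and $\beta_2$ an integer power of $\ab$.

Take $\xi \in \Lambda$ in (\ref{eqn:lines}). Since $p_1$ and
$\iota_1 : E \to X$ are finite, we see that $\beta_1 \Lambda$ has
finite image in $\bC/\Lambda$. Thus, $\beta_1 = \gamma/\gamma'$, where
$\gamma,\gamma' \in \Lambda$ and $\gamma' \neq 0$.

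For $\ell \geq 1$, let $x_{\ell} \in E$ be the image of
$1/(\alpha^{\ell} - 1)$; this is a torsion point, fixed by
$\alpha^{\ell}$. The points $\iota_1(\gamma' x_{\ell})$ and
$\iota_1(\gamma x_{\ell})$ are fixed by $f^{\ell}$, and form a point
of $\Sigma$ by (\ref{eqn:lines}). In view of (c), they lie in the same
cycle of $f$. So one of them is sent to the other by at most $\ell/2$
iterations of $f$: there exist integers $0 \leq a, a' \leq \ell/2$
such that
\[ \iota_1(\alpha^a \gamma x_{\ell}) =
\iota_1(\alpha^{a'} \gamma' x_{\ell}). \]
By Lemma \ref{lem:common} (iii), it follows that
\[ 2 (\alpha^a \gamma - \alpha^{a'} \gamma') \in
(\alpha^{\ell} - 1) \Lambda. \]
The absolute value of the left-hand side is at most
$2 (|\gamma| + |\gamma'|) \, |\alpha|^{\ell/2}$, while that of any
nonzero element of the right-hand side is at least
$|\alpha|^{\ell} - 1$. Taking $\ell$ large, we obtain
$\alpha^a \gamma = \alpha^{a'} \gamma'$. This proves the assertion on
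$\beta_1$. That on $\beta_2$ is obtained in the same way, with
$\iota_2$ and $\ab$.

\medskip

\noindent
{\bf Step 3:} we conclude. Since $\beta_2 = \pm \beta_1$ and
$\alpha, \ab$ are multiplicatively independent, Step 2 yields
$\beta_1 = 1$. So $\Sigma$ contains the diagonal of the curve
$\iota_1(E)$. On this diagonal, $p_1^*(L)$ and $p_2^*(L)$ have the same
positive degree, which contradicts (d).
\end{proof}

\subsection{Nonspecial subvarieties of projective spaces}
\label{subsec:main}

We may now disprove Conjecture \ref{conj:dmm} for projective spaces:

\begin{theorem}\label{thm:proj}
There exist an integer $N$, an endomorphism $F$ of $\bP^N$ of degree
at least $2$, and an irreducible curve $V \subset \bP^N$ that contains
infinitely many preperiodic points of $F$ and is not special.

More precisely, let $(X,f,V)$ be either $(X_1,f_1,V_1)$ or
$(X_2,f_2,V_2)$, and let $X \subset \bP^N$ and $F$ be as in Proposition
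\ref{prop:ext}. Then the preperiodic points of $F$ are dense in $V$,
but $V$ is not special for $F$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:ext} applies in view of Lemma \ref{lem:common}
(i). As $F$ extends an iterate of $f$, its preperiodic points are
dense in $V$.

Suppose that $V$ is special for $F$, and let $n$, $Z$, $\psi$ be as in
Definition \ref{def:special}. By Lemma \ref{lem:cm} (ii), the union of
the $F^{nj}(V)$ is dense in $X$; hence $X \subseteq Z$. We have
$Z \neq X$ by Theorems \ref{thm:three} and \ref{thm:two}. So we are in
the setting of Corollary \ref{cor:cycle}, whose notation we keep.

Choose a subvariety $\tilde V \subseteq \tilde Z$ such that
$\eta(\tilde V) = V$. It is preperiodic under $\tilde\psi$; thus,
$\tilde\psi^i(\tilde V) = \tilde\psi^j(\tilde V)$ for some
$i > j \geq 0$. Consider the closed subsets
\[ \tilde\Sigma := \{ (z,z') \in \eta^{-1}(X) \times \eta^{-1}(X)
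~\vert~ \tilde\psi^i(z) = \tilde\psi^j(z') \}, \quad
\Sigma := (\eta \times \eta)(\tilde\Sigma) \subseteq X \times X, \]
with their reduced structures. We check that $\Sigma$ satisfies the
conditions of Proposition \ref{prop:corr}; this will yield the desired
contradiction.

The set $\tilde\Sigma$ is stable under $G \times G$, since $G$
stabilizes $\eta^{-1}(X)$ and commutes with $\tilde\psi$. Also, its
first projection is finite, since so is $\tilde\psi$. This implies
(a). Condition (b) follows from the equality
$\tilde\psi^i(\tilde V) = \tilde\psi^j(\tilde V)$.

For (c), let $(z,z') \in \tilde\Sigma$, where $\eta(z)$ is periodic.
Then the orbit of $z$ under $G$ is finite, and hence so is that of
$(z,z')$ under $G \times G$. So some $(G^{\ell}(z),G^{\ell}(z'))$ is a
periodic point of $\tilde\Sigma$. By Corollary \ref{cor:cycle}, the
points $F^{n\ell}(\eta(z))$ and $F^{n\ell}(\eta(z'))$ lie in the same
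cycle of $F$. Thus, the orbits of $\eta(z)$ and $\eta(z')$ under $f$
meet.

Finally, let $L$ be an ample line bundle on $Z$ such that
$\psi^*(L) \cong L^{\otimes e}$, where $e \geq 2$. We have
$\psi^i \circ p_1 = \psi^j \circ p_2$ on $\Sigma$. So (d) holds for the
restriction of $L$ to $X$, with $e_1 = e^i$ and $e_2 = e^j$.
\end{proof}

\end{document}
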